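\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sbar}{\overline{\mathbb S}}
\newcommand{\kbar}{\bar k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\HH}{\mathrm H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Ll}{\mathcal L}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\coAlg}{\operatorname{coCAlg}}
\newcommand{\Map}{\operatorname{Map}}
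\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pt}{\operatorname{Pt}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatorname{colim}}

\title{Hopf algebras over the sphere,\\ $p$-compact groups, and homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the finite connective cocommutative Hopf algebras over the
$p$-complete sphere spectrum. The connected ones are exactly the unramified
twists of group rings of connected $p$-compact groups, so they are classified
by a $p$-adic root datum and an outer automorphism. In the disconnected case
there is also a normal subgroup of multiplicative type. The main step is to
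show that the coalgebraic Frobenius of a finite Hopf algebra is automatically
flat.

We also prove a recognition theorem without finiteness hypotheses. The
$\infty$-category of all pointed connected homotopy types, with arbitrary
fundamental group, is equivalent to that of connective cocommutative Hopf
algebras over the sphere with trivialized Frobenius and free abelian $\pi_0$.
\end{abstract}

\tableofcontents

\section{Introduction}

The spherical group ring $\Sph[G]=\Sigma^\infty_+G$ of a loop space $G$ is a
cocommutative Hopf algebra in spectra, i.e.\ a group object in
$\E_\infty$-coalgebras. In the search for stable models of unstable homotopy
theory one would like to know which Hopf algebras arise in this way. Over a
field of characteristic $p$ few do: the Hopf algebras concentrated in degree
zero already include all finite group schemes. We show that over the sphere
the situation is much more rigid. The reason is the coalgebraic Frobenius of
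Nikolaus \cite{NikICM,Nik}, which owes its existence to the Segal conjecture.

Fix a prime $p$. We call a Hopf algebra $H$ over the $p$-complete sphere
$\Sph_p$ \emph{finite} if it is connective and $\HH_*(H;\Fp)$ has finite total
dimension, and \emph{connected} if $\HH_0(H;\Fp)=\Fp$. By a \emph{$p$-compact
group} we mean a group anima $G$ with $p$-complete components and
finite-dimensional mod $p$ homology.\footnote{Dwyer and Wilkerson \cite{DW}
also ask that $\pi_0G$ be a $p$-group. We allow any finite group.} Its
completed group ring $\Sph_p[G]$ is a finite Hopf algebra. More examples come
from Galois descent. Let $\Sbar$ be the spherical Witt vectors of
$\overline{\mathbb F}_p$, with Frobenius automorphism $\sigma$. The
\emph{twist} of a finite Hopf algebra $H$ by an automorphism $\alpha$ is
\[
 H_\alpha=(\Sbar\otimes H)^{h\Z},
\]
where the generator acts by $\sigma\otimes\alpha$.

\begin{thm}\label{thm:connected}
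The functor $(G,\alpha)\mapsto\Sph_p[G]_\alpha$ is an equivalence from the
$\infty$-category of connected $p$-compact groups with an automorphism to the
$\infty$-category of connected finite Hopf algebras over $\Sph_p$.
Consequently, equivalence classes of such Hopf algebras correspond to
isomorphism classes of pairs $(\mathbf D,\tau)$, where $\mathbf D$ is a root
datum over $\Z_p$ and $\tau\in\Out(\mathbf D)$.
\end{thm}

This has the same form as the classification of connected reductive groups
over a finite field, with $\Z$ replaced by $\Z_p$. The hypotheses mention
neither spaces nor the Frobenius, and yet they single out the compact Lie
groups together with the exotic $p$-compact groups. For example, for odd $p$
and $n\geq1$ the spectrum $\Sph_p\oplus\Sigma^{2n-1}\Sph_p$ carries a Hopf
algebra structure exactly when $n$ divides $p-1$.

Without connectedness there is one more source of examples. For a finite
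abelian $p$-group $A$, the dual $\Sph_p^A$ of $\Sph_p[A]$ is a finite Hopf
algebra. For $A=\Z/p$ it lifts the group scheme $\mu_p$.

\begin{thm}\label{thm:finite}
Every finite Hopf algebra over $\Sph_p$ is equivalent to
\[
 \bigl(\Sph_p^A\rtimes\Sph_p[G]\bigr)_\alpha ,
\]
where $G$ is a $p$-compact group, $A$ is a finite abelian $p$-group with an
action of $\pi_0G$, and $\alpha$ is an automorphism of the pair $(G,A)$. The
triple $(G,A,\alpha)$ is unique up to equivalence.
\end{thm}

Both results rest on the following property of the coalgebraic Frobenius
$\varphi\colon H\to H$. In view of Kunz's theorem \cite{Kunz}, it can be read
as saying that finite Hopf algebras over the sphere are always regular.

\begin{thm}\label{thm:flat}
Let $H$ be a finite Hopf algebra over $\Sph_p$ and $\Lambda=\HH_*(H;\Fp)$.
Regarded as a left module over itself through $\varphi_*$, the algebra
$\Lambda$ is projective and generated in degree zero. In particular, if $H$ is
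connected, then $\varphi$ is an equivalence.
\end{thm}

\subsection*{Previously known results}

The classification of connected $p$-compact groups by root data is due to
Andersen--Grodal--M\o ller--Viruel \cite{AGMV} and Andersen--Grodal \cite{AG}.
We use it only for the second sentence of Theorem~\ref{thm:connected}. Their
spherical group rings were studied by Rognes \cite{Rog}.

Mandell \cite{Man} characterized the cochain algebras of simply connected
spaces of finite type by a condition on the power operation $Q^0$.
Bachmann--Burklund \cite{BB} extended this to coalgebras, and Yuan \cite{Yuan}
and Riedel \cite{Rie} lifted such models to the sphere. We use the theorems of
\cite{BB} and \cite{Rie} in an essential way. In these characterizations, as
in the theory of perfect algebras of Burklund--Subramanian \cite{BS},
invertibility of the Frobenius is a hypothesis. In Theorem~\ref{thm:flat} it
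is the conclusion.

Several particular groups are known not to lift to the sphere, among them
$\widehat{\mathbb G}_a$, $\mathbb G_a$ and $\mathrm{GL}_n$ for $n>1$
\cite{Ell,Dev,Sza}. These results concern flat lifts. We do not know of an
earlier classification of finite Hopf algebras over the sphere.

Two ideas in the proof of Theorem~\ref{thm:flat} have precedents. Dwyer and
Wilkerson \cite{DW} use the finiteness of the $C_p$-space $G^p/G$ to find
elements of order $p$ in a $p$-compact group. Lifting to the sphere in order
to compute a Tate construction appears in Mathew's proof of Kaledin's
degeneration theorem \cite{Mat}.

\subsection*{Without finiteness: a model for all homotopy types}

For infinite Hopf algebras the Frobenius need not be invertible, and we impose
its triviality as structure. Nikolaus \cite[Theorem 1.3]{Nik} refines
$\varphi$ to an action of $B\mathbb N$ on bounded-below $p$-complete
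coalgebras. On the full subcategory $\coAlg_p^{\mathrm{perf}}$ of connective
coalgebras with invertible Frobenius this extends to an action of $S^1=B\Z$.
Following Yuan's definition for algebras, put
\[
 \coAlg_p^{\varphi=1}=(\coAlg_p^{\mathrm{perf}})^{hS^1},\qquad
 \coAlg^{\varphi=1}=\coAlg\times_{\prod_p\coAlg_p}\prod_p\coAlg_p^{\varphi=1}.
\]
Here $\coAlg$ and $\coAlg_p$ denote connective coalgebras in spectra and in
$p$-complete spectra. A \emph{Frobenius-fixed Hopf algebra} is a group object
of $\coAlg^{\varphi=1}$.

\begin{thm}\label{thm:all}
The functor $X\mapsto\Sph[\Omega X]$ is an equivalence from the
$\infty$-category of all pointed connected anima to the $\infty$-category of
Frobenius-fixed Hopf algebras $H$ for which $\pi_0H$ is a free abelian group.
The inverse sends $H$ to $B\Map_{\coAlg^{\varphi=1}}(\Sph,H)$.
\end{thm}

There is no assumption of finiteness or nilpotence, and no completion of $X$
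is taken. The idea of describing homotopy types by a trivialized Frobenius is
due to Nikolaus \cite[Section 4]{NikICM}. Yuan \cite[Theorem C]{Yuan} proved
full faithfulness of the dual construction on finite simply connected
complexes. The integral models of Horel \cite{Hor} and Antieau \cite{Ant}
apply to nilpotent anima of finite type, and those of Blomquist--Harper
\cite{BH} and Heuts \cite{Heu} to simply connected anima. Arbitrary
fundamental groups have been approached through strict simplicial coalgebras
and their cobar constructions \cite{RWZ}.

Work of Nikolaus and Riedel removing finiteness assumptions from Yuan's theorem
is announced in \cite{Nik}; see also the introduction of \cite{Rie}. The simply
connected step in our proof, Proposition~\ref{prop:sc}, belongs to that
program, and we claim no priority for it.

\subsection*{Notation}

We write $k=\Fp$ and $\kbar=\overline{\mathbb F}_p$, so that
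$k\otimes\Sbar=\kbar$. Homology has coefficients in $k$ unless others are
indicated. Modules over $\Sph_p$ and $\Sbar$ are $p$-complete, and their tensor
products and colimits are completed. Coalgebras are counital
$\E_\infty$-coalgebras, and over $\Sph$, $\Sph_p$ and $\Sbar$ they are
assumed connective. Their categorical product is the tensor product. A module
over $\Sph_p$ or $\Sbar$ is called finite if it is connective and its homology
over the residue field is finite-dimensional; it then has a finite cell
structure. We write $\Map$ for mapping anima, $\hom$ for mapping spectra, and
$A[n]$ for a shifted Eilenberg--MacLane spectrum.

\part{Finite Hopf algebras}

Section~\ref{sec:frob} collects the results that we quote. We prove
Theorem~\ref{thm:flat} in Section~\ref{sec:flat}.
Section~\ref{sec:fibers} develops some elementary homotopy theory of
coalgebras, which is also needed in Part~\ref{part:all}.
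Theorems~\ref{thm:connected} and~\ref{thm:finite} are proved in
Sections~\ref{sec:perfect} and~\ref{sec:mult}.

\section{The Frobenius and $p$-adic homotopy theory}\label{sec:frob}

The Tate diagonal $\Delta\colon X\to(X^{\otimes p})^{tC_p}$ is a lax symmetric
monoidal transformation of exact functors. It is an equivalence when $X$ is
bounded below and $p$-complete \cite[Theorem III.1.7, Proposition III.3.1]{NS}.
By \cite[Theorem 1.3]{Nik}, the composite
\begin{equation}\label{eq:frob}
 \varphi\colon C\longrightarrow C^{tC_p}
 \xrightarrow{\ \delta^{tC_p}\ }(C^{\otimes p})^{tC_p}
 \xrightarrow{\ \Delta^{-1}\ }C
\end{equation}
underlies a natural endomorphism of the identity functor of $\coAlg_p$. Here
$\delta$ is the $p$-fold comultiplication. By naturality $\varphi$ is
compatible with all limits and colimits of coalgebras. Thus
$\varphi_{C\otimes D}=\varphi_C\otimes\varphi_D$, and $\varphi$ is the identity
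on $\Sph_p[X]$ for every anima $X$. We call $C$ \emph{perfect} if $\varphi$ is
an equivalence. This can be tested on homology.

Let $\kappa$ be $k$ or $\kbar$, let $W$ be a wedge of $n$-spheres with
$n\geq0$, and put $V[n]=\kappa\otimes\Sigma^\infty W$. For a coalgebra $D$ over
$\kappa$, Bachmann and Burklund \cite[\S3]{BB} define an operation $F$ on
$\Map_\kappa(D,V[n])$. It sends $x$ to
\[
 D\to(D^{\otimes_\kappa p})^{tC_p}\xrightarrow{x^{\otimes p}}
 (V[n]^{\otimes_\kappa p})^{tC_p}\simeq V[n]^{tC_p}\to V[n].
\]
The equivalence comes from the diagonal of $W$, and the last map takes the
constant coefficient. For $W=S^n$ this is the Frobenius-semilinear power
operation $Q^0$ on $\HH^n(D;\kappa)$. For $n=0$ that operation is the $p$-th
power.

\begin{thm}[Riedel, Bachmann--Burklund]\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item[(a)] Let $(R,\kappa)$ be $(\Sph_p,k)$ or $(\Sbar,\kbar)$. For a connected
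anima $X$ and a connective coalgebra $C$ over $R$, base change is an
equivalence $\Map(C,R[X])\to\Map(\kappa\otimes_RC,\kappa[X])$ of anima of
coalgebra maps \cite[Theorem A]{Rie}.
\item[(b)] The functor $X\mapsto\kbar[X]$ from $p$-complete nilpotent anima to
coalgebras over $\kbar$ is fully faithful. Let $D$ be a connective coalgebra
over $\kbar$ with $\pi_0D=\kbar$, $\pi_1D=0$ and each $\pi_nD$
finite-dimensional. If $F$ is bijective on $\HH^*(D;\kbar)$, then
$D\simeq\kbar[X]$ for a simply connected $p$-complete $X$
\cite[Theorems 1.2 and 1.3]{BB}.\footnote{The hypothesis in \cite{BB} is that
the homotopy groups be spanned by Frobenius-fixed vectors. In finite dimensions
this is equivalent to bijectivity of $F$, by Lang's theorem.}
\item[(c)] For $\kappa=k$ and $V$ of any dimension, $F$ fixes the fundamental
class $\iota\colon k[K(V,n)]\to V[n]$. Composition with $\iota$ lifts to an
equivalence $\Map(D,k[K(V,n)])\simeq\fib(1-F)$, natural in the coalgebra $D$
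\cite[\S\S3 and 7]{BB}.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:F}
For $C\in\coAlg_p$, the operation $F$ on
$\Map_k(k\otimes C,V[n])=\Map_{\Sp}(C,V[n])$ is precomposition with $\varphi$,
naturally in $C$. In particular $\varphi^*x=x^p$ for $x\in\HH^0(C)$.
\end{lemma}

\begin{proof}
Let $u$ be the composite of the Tate diagonal of the spectrum $V[n]$ with the
maps
$(V[n]^{\otimes p})^{tC_p}\to(V[n]^{\otimes_kp})^{tC_p}\to V[n]$.
Formula \eqref{eq:frob} and naturality of $\Delta$ give
$F(x)\simeq u\circ x\circ\varphi$, naturally in $C$ and $x$. Taking
$C=\Sph_p[K(V,n)]$ and $x=\iota$ shows that $u\iota\simeq\iota$. Since $\iota$
is surjective on $\pi_n$, the self-map $u$ of $V[n]$ is the identity.
\end{proof}

\section{The flatness of the Frobenius}\label{sec:flat}

In this section $H$ is a finite Hopf algebra over $\Sph_p$. Put
$U=k\otimes H$, $\Lambda=\pi_*U$ and $K=k^{tC_p}$, and choose a non-zero class
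$t\in\HH^2(BC_p)$.

Let $\Mm$ be the category of left $U$-modules. We call a module
finite-dimensional if its total homotopy is. The diagonal action makes the
tensor product over $k$ a $k$-linear symmetric monoidal structure on $\Mm$
\cite[\S2.2]{Rak}, which we write as $\otimes$. Since $U$ is a group object,
the shear map identifies $U\otimes N$ with the free module on the underlying
$k$-module of $N$. By adjunction, this says that the forgetful functor to
$k$-modules preserves internal homs. Hence for finite-dimensional $N$ the module
$U\otimes N$ is compact and $N$ is dualizable.

The comultiplication $\delta\colon H\to H^{\otimes p}$ is a $C_p$-equivariant
map of $\E_1$-algebras. So \eqref{eq:frob} exhibits $\varphi$ as a map of
$\E_1$-algebras, and this is the structure we use here. Restriction of scalars
gives
\[
 M=\varphi^*U\in\Mm,\qquad E=\delta^*(k\otimes H^{\otimes p})\in\Mm^{BC_p}.
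\]
The underlying module of $E$ is $U^{\otimes p}$, which is free. We want to
show that $M$ is projective. The link between them is the following lemma, which
is where it matters that $U$ is defined over the sphere.

\begin{lemma}\label{lem:tate}
There is an equivalence of $U$-modules $E^{tC_p}\simeq M\otimes_kK$ under which
the map induced by $t\colon E\to E[2]$ is multiplication by $t$ on $K$.
\end{lemma}

\begin{proof}
The definition of $\varphi$ and the lax monoidal structure of the Tate
construction give a commutative square of $\E_1$-algebras over $K$
\[
\begin{tikzcd}[column sep=large]
 K\otimes H\ar[r,"1\otimes\varphi"]\ar[d]&K\otimes H\ar[d]\\
 (k\otimes H)^{tC_p}\ar[r,"(1\otimes\delta)^{tC_p}"]&
 (k\otimes H^{\otimes p})^{tC_p}.
\end{tikzcd}
\]
The left vertical map is induced by $H\to H^{tC_p}$ and the right one by
$\Delta$. Each is a natural transformation between exact functors of the
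underlying spectrum of $H$, and is an equivalence for $\Sph_p$. As $H$ is
finite, both are equivalences. Thus $E^{tC_p}$, as a module over
$K\otimes H=K\otimes_kU$, is the restriction of $K\otimes H$ along
$1\otimes\varphi$. The class $t$ acts through $K$.
\end{proof}

\begin{lemma}\label{lem:ext}
For every finite-dimensional $N\in\Mm$, the graded vector space
$\Ext_U^*(M,N)=\pi_{-*}\hom_U(M,N)$ has finite total dimension.
\end{lemma}

\begin{proof}
Consider the $k$-module with $C_p$-action $Z=\hom_U(M\otimes E,N\otimes E)$.
It is finite-dimensional because $M\otimes E$ is compact as a $U$-module.
Therefore $\pi_*Z^{hC_p}$ is a finitely generated $k[t]$-module. Its elements
are the homotopy classes of maps from $M\otimes E$ to shifts of $N\otimes E$ in
$\Mm^{BC_p}$. It suffices to show that the map of graded $k[t]$-modules
\[
 \Ext_U^*(M,N)\otimes_kk[t]\longrightarrow\pi_{-*}Z^{hC_p},\qquad
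 x\otimes t^a\longmapsto x\otimes\bigl(t^a\colon E\to E[2a]\bigr),
\]
is injective.

Suppose that a homogeneous element $\sum_ax_a\otimes t^a$ of degree $j$ lies in
the kernel. Tensoring with a dualizable module preserves limits and colimits.
It therefore commutes with $(-)^{tC_p}$, naturally in that module. Applying the
Tate construction and Lemma~\ref{lem:tate}, we find that
\[
 \sum_ax_a\otimes\id_M\otimes t^a\colon\
 (M\otimes M)\otimes_kK\longrightarrow(N\otimes M)\otimes_kK[j]
\]
is null in $\Mm$. Precompose with the unit $k\to K$, and postcompose with a
$k$-linear map $K\to k[-2a]$ sending $t^a$ to $1$. This gives
$x_a\otimes\id_M=0$ for each $a$. By the triangle identity, any map
$x\colon M\to N'$ equals the composite
\[
 M\xrightarrow{\mathrm{coev}\otimes1}M\otimes M^\vee\otimes M
 \xrightarrow{x\otimes1\otimes1}N'\otimes M^\vee\otimes M
 \xrightarrow{1\otimes\mathrm{ev}}N'.
\]
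So $x_a\otimes\id_M=0$ implies $x_a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We first show that $M$ is compact. For a simple right $\Lambda_0$-module $S$,
the $k$-linear dual of $S\otimes_UM$ is $\hom_U(M,\hom_k(S,k))$. Hence
$S\otimes_UM$ is bounded by Lemma~\ref{lem:ext}. There are finitely many such
$S$, and every right $\Lambda_0$-module has a finite filtration whose layers
are sums of them. So $M$ has finite Tor-amplitude. As $U$ is left Noetherian
and $\pi_*M$ is finite, $M$ is compact
\cite[Propositions 7.2.4.17 and 7.2.4.23]{HA}.

Let $d$ be the top degree of $\Lambda$. The linear dual of a
finite-dimensional graded Hopf algebra is a free module of rank one, by the
graded form of the Larson--Sweedler theorem \cite{LS}. A generator must lie in
degree $-d$, and it gives an equivalence of left modules
$U\simeq\hom_k(U,k)[d]$. Consequently
\[
 \hom_U(M,U)\simeq\hom_k(M,k)[d].
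\]
This is connective, because $\pi_*M=\Lambda$ vanishes above degree $d$. By
compactness, $\hom_U(M,N)\simeq\hom_U(M,U)\otimes_UN$ is then connective for
every connective $N$.

Now choose $U^{\oplus r}\to M$ surjective on $\pi_0$. Its fiber $N$ is
connective, so the boundary map $M\to N[1]$ is null. Thus $M$ is a retract of
$U^{\oplus r}$, which proves the first assertion. If $H$ is connected, then
$\pi_*M$ is generated by $1$. So $\varphi_*$ is surjective, hence bijective.
\end{proof}

\begin{remark}
Theorems~\ref{thm:connected} and~\ref{thm:flat} have no analogue over $\Z_p$ or
$\Fp$. The exterior Hopf algebra $\Z\oplus\Z[1]$ of \cite{Rak}, whose
generator has weight one for an auxiliary grading, is finite and connected.
The operation $Q^0$ multiplies weights by $p$, so it vanishes on $\HH^1$.
\end{remark}

\section{Fibers and components of coalgebras}\label{sec:fibers}

Let $(R,\kappa)$ be one of $(\Sph,\Z)$, $(\Sph_p,k)$ and $(\Sbar,\kbar)$. In
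this section $\Cc$ is the category of connective coalgebras over $R$, or
$\coAlg^{\varphi=1}$ with $R=\Sph$, or $\coAlg_p^{\varphi=1}$ with
$R=\Sph_p$. In each case the forgetful functor to $R$-modules is conservative,
creates colimits, and takes finite products to tensor products. Connectivity
and cofibers always refer to underlying modules, and
$\HH_*(C;\kappa)=\pi_*(\kappa\otimes_RC)$.

Let $X\mapsto R[X]$ be the colimit-preserving functor from anima to $\Cc$
which sends the point to the terminal object $R$. It preserves finite products
and has the right adjoint $\Pt=\Map_\Cc(R,-)$. We get an induced adjunction on
group objects.

A coalgebra is the same as a symmetric monoidal functor $I\mapsto C^{\otimes I}$
on $(\Fin^{\op},\sqcup)$. So coalgebras form a full subcategory of the category
$\Ll$ of lax symmetric monoidal functors from $\Fin^{\op}$ to $R$-modules.

\begin{lemma}\label{lem:limits}
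Let $(C_i)$ be a diagram in $\Cc$. Suppose that the limit of the underlying
modules is connective and that
$(\lim C_i)^{\otimes I}\to\lim C_i^{\otimes I}$ is an equivalence for every
finite set $I$. Then the diagram has a limit in $\Cc$, computed on underlying
modules.
\end{lemma}

\begin{proof}
Limits in $\Ll$ are pointwise, and the hypothesis says that this one is a
connective coalgebra. For the Frobenius-fixed categories, note that the
hypothesis is preserved by $p$-completion and that a limit of perfect
coalgebras is perfect. The limit therefore exists in each category entering
the definition of $\Cc$ and is preserved by the functors between them.
\end{proof}

We call a pointed object $R\to B$ of $\Cc$ \emph{simply connected} if the
cofiber $\bar B$ is $2$-connective. A group object is \emph{connected} if the
cofiber of its unit is $1$-connective.

\begin{lemma}\label{lem:fiber}
Let $B$ be simply connected. Every map $C\to B$ has a fiber $\fib(C)$ in $\Cc$,
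and $\fib\colon\Cc_{/B}\to\Cc$ preserves geometric realizations. A map
$C\to C'$ over $B$ has $m$-connective cofiber if and only if
$\fib(C)\to\fib(C')$ does.
\end{lemma}

\begin{proof}
In any category with finite products, a limit of the cobar construction
$Y^\bullet=C\times B^{\times\bullet}$ is a fiber of $C\to B$. On underlying
modules, the $s$-th layer of its Tot tower is
$\Omega^s(C\otimes\bar B^{\otimes s})$, which is $s$-connective. Hence
$\Tot Y^\bullet$ is connective, and its formation commutes with realizations
in $C$ and with tensoring by connective modules. It follows that
$(\Tot Y^\bullet)^{\otimes I}$ is the limit of the multicosimplicial tensor
power of $Y^\bullet$, and hence of its diagonal. So Lemma~\ref{lem:limits}
applies.

Let $Q$ be the cofiber of $C\to C'$ and $Q'$ that of the map on fibers. Then
$Q'$ is the limit of a tower with layers $\Omega^s(Q\otimes\bar B^{\otimes s})$
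for $s\geq0$. If $Q$ is $j$-connective, the fiber of $Q'\to Q$ is therefore
$(j+1)$-connective. Thus $Q$ and $Q'$ have the same connectivity.
\end{proof}

For a group object $H$ acting on $D$, write $D/H=|D\times H^{\times\bullet}|$
and $BH=R/H$. The next lemma is a form of the Eilenberg--Moore theorem.

\begin{lemma}\label{lem:EM}
If $H$ is connected, then $BH$ is simply connected and $D\to D/H\to BH$ is a
fiber sequence in $\Cc$. In particular, $R[-]$ preserves fiber sequences of
anima with simply connected base.
\end{lemma}

\begin{proof}
The first claim follows from the skeletal filtration. Let $c(D)$ be the cofiber
of $D\to\fib(D/H)$, and put $Z=c(H)$. The functor $c$ preserves realizations.
For a free $H$-object $D'\times H$, the quotient $D'$ maps to $BH$ through the
base point, so $c(D'\times H)=D'\otimes Z$. By the bar resolution it suffices
to prove $Z=0$.

For the terminal $H$-object we have $c(R)=0$, so
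$|H^{\otimes\bullet}\otimes Z|=0$. Suppose that $Z$ is $m$-connective. The
degeneracies give a map from the constant simplicial object $Z$ to
$H^{\otimes\bullet}\otimes Z$. Its cofiber is levelwise $(m+1)$-connective and
vanishes in simplicial degree zero. The realization of this cofiber is
$\Sigma Z$, which is therefore $(m+2)$-connective. By induction $Z=0$.

For the last claim, let $\Omega X$ act on the fiber of a map to $X$ and apply
$R[-]$.
\end{proof}

\begin{lemma}\label{lem:components}
Let $C\in\Cc$.
\begin{enumerate}
\item[(a)] For each idempotent $e\in\HH^0(C;\kappa)$ there is a monomorphism
$C_e\to C$ through which a map $f\colon D\to C$ factors if and only if
$f^*e=1$. The module $C_e$ is a summand of $C$ whose homology is the image of
cap product with $e$. Its formation commutes with base change from $\Sph_p$ to
$\Sbar$.
\item[(b)] Suppose that $\HH_0(C;\kappa)$ has a basis $S$ of grouplike
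elements, and let $C_s$ belong to the idempotent dual to $s\in S$. Then
$C\simeq\coprod_sC_s$ and $\Pt(C)\simeq\coprod_s\Pt(C_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T=R[\{0,1\}]$. By duality, coalgebra maps $C\to T$ are the same as maps of
$\E_\infty$-$R$-algebras $R\times R\to\hom_R(C,R)$. The ring $R$ is built from
$\kappa$ by square-zero extensions and limits of towers, and $\hom_R(C,-)$
preserves both. As $R\times R$ is \'etale, the anima of such maps is the set of
idempotents in $\HH^0(C;\kappa)$. Taking $S^1$-fixed points does not change a
set, so this also computes $\Map_\Cc(C,T)$ in the Frobenius-fixed cases.

Consider the map $C\to T$ given by $e$. The cobar construction for
$C\times_TT$ is split, with limit $C$. On modules it is the direct sum of the
cobar constructions for the fibers over the two points of $T$. The limits of
these are thus summands of $C$ and are preserved by every exact functor. As in
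Lemma~\ref{lem:fiber}, they underlie fibers $C_e$ and $C_{1-e}$ in $\Cc$. We
have $C=C_e\oplus C_{1-e}$, and $e$ restricts to $1$ and $0$ on the two
summands. This proves (a).

In (b), the homology of $C$ over any residue field of $\kappa$ is a comodule
over $\kappa[S]$. So it is $S$-graded, and the piece of degree $s$ is the
homology of $C_s$. Hence $\coprod C_s\to C$ is an equivalence. A point of $C$
determines a grouplike element $s\in S$, and by (a) it factors through exactly
this $C_s$.
\end{proof}

\begin{prop}\label{prop:deloop}
Let $H$ be a group object of $\Cc$ such that $\HH_0(H;\kappa)$ has a basis of
grouplike elements. The component $H^\circ$ of the unit is a connected
subgroup. Suppose that $X=\Pt(BH^\circ)$ is simply connected and that the
counit $R[X]\to BH^\circ$ is an equivalence. Then the counit $R[\Pt H]\to H$ is
an equivalence, and each component of $\Pt H$ is equivalent to $\Omega X$.
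\end{prop}

\begin{proof}
The grouplike elements form a group $\pi$. For every $D$, passing to $\HH_0$ is
a homomorphism from $\Map(D,H)$ to the group of coalgebra maps
$\HH_0(D;\kappa)\to\kappa[\pi]$. By Lemma~\ref{lem:components}(a),
$\Map(D,H_g)$ is the preimage of the constant map with value $g\in\pi$. So
$H^\circ$ is a subgroup, it acts on each $H_g$ from the right, and the shear map
$H_g\times H^\circ\to H_g\times H_g$ is an equivalence.

Dividing by the action on the second factors gives
$H_g\simeq H_g\times(H_g/H^\circ)$, compatibly with the projections to $H_g$.
The module $H_g$ has $R$ as a retract, since its counit is surjective on
$\pi_0$. Therefore $H_g/H^\circ\simeq R$. By Lemma~\ref{lem:EM}, $H_g$ is the
fiber of a map $x\colon R\to BH^\circ$. Hence $\Pt(H_g)$ is the anima of paths
from $x$ to the base point in $X$, which is equivalent to $\Omega X$. Again by
Lemma~\ref{lem:EM}, $R[\Pt H_g]$ is the fiber of $x\colon R\to R[X]$. So the
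counit is an equivalence for each $H_g$, and Lemma~\ref{lem:components}(b)
finishes the proof.
\end{proof}

\section{Perfect Hopf algebras}\label{sec:perfect}

\begin{lemma}\label{lem:descent}
Base change is a symmetric monoidal equivalence from finite $\Sph_p$-modules to
finite $\Sbar$-modules with a $\sigma$-semilinear automorphism. Its inverse is
$Y\mapsto Y^{h\Z}$.
\end{lemma}

\begin{proof}
Let $\theta$ be a Frobenius-semilinear bijection of a finite-dimensional
$\kbar$-vector space $V$. By Lang's theorem, $1-\theta$ is surjective and
$\kbar\otimes_kV^\theta\to V$ is bijective. The spectrum
$Y^{h\Z}=\fib(1-\theta)$ is bounded below and $p$-complete, and it follows that
its homology is $\HH_*(Y)^\theta$. So it is finite, and the unit and counit of
the adjunction are homology isomorphisms.
\end{proof}

The same descent statement follows for finite Hopf algebras. This gives the
twists $H_\alpha$ their Hopf algebra structure.

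\begin{prop}\label{prop:perfect}
The functor $(G,\alpha)\mapsto\Sph_p[G]_\alpha$ is an equivalence from
$p$-compact groups with an automorphism to perfect finite Hopf algebras over
$\Sph_p$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:quoted}(a) and (b), the unit $X\to\Pt\Sbar[X]$ is an
equivalence for connected nilpotent $p$-complete $X$. By
Lemma~\ref{lem:components}(b) the same holds for every $p$-compact group. Thus
$G\mapsto\Sbar[G]$ is a fully faithful functor to finite Hopf algebras over
$\Sbar$. It is $\Z$-equivariant for the trivial action on the source and the
action through $\sigma$ on the target. Taking fixed points and using
Lemma~\ref{lem:descent}, we see that the functor in the statement is fully
faithful. Its essential image consists of those $H$ for which $\Sbar\otimes H$
is the group ring of a $p$-compact group $G$.

By Lemma~\ref{lem:F}, the operation $F$ on $\HH^*(H;\kbar)$ is the semilinear
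extension of $\varphi^*$. It is bijective on $\HH^*(G;\kbar)$, so every $H$ in
the essential image is perfect.

Conversely, let $H$ be perfect. The finite algebra $\HH^0(H)$ is reduced by
Lemma~\ref{lem:F}. So $\HH_0(H;\kbar)$ has a basis of grouplike elements, and
the idempotent belonging to the unit is defined over $k$. It cuts out a
connected subgroup $H^\circ$ of $H$ whose base change is
$(\Sbar\otimes H)^\circ$. This subgroup is perfect, since $\varphi_*$ is
injective on its finite-dimensional homology. Hence $BH^\circ$ is perfect. It
is also simply connected and has finite-dimensional homology in each degree.

Theorem~\ref{thm:quoted}(b) gives $\kbar\otimes BH^\circ\simeq\kbar[X]$ with $X$
simply connected and $p$-complete. By Theorem~\ref{thm:quoted}(a), this lifts
to an equivalence $\Sbar\otimes BH^\circ\simeq\Sbar[X]$. As
$X\simeq\Pt\Sbar[X]$, Proposition~\ref{prop:deloop} applies. It shows that
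$\Sbar\otimes H\simeq\Sbar[G]$ for a group $G$ whose components are equivalent
to $\Omega X$. These are $p$-complete and $G$ has finite-dimensional homology,
so $G$ is a $p$-compact group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
Connected finite Hopf algebras are perfect by Theorem~\ref{thm:flat}, so the
equivalence follows from Proposition~\ref{prop:perfect}. Pairs $(G,\alpha)$ are
classified by $G$ and the conjugacy class of $\alpha$ in $\pi_0\Aut(G)$. Since
$BG$ is simply connected, this group is the group of free homotopy classes of
self-equivalences of $BG$. By \cite[Theorem 1.2]{AG}, connected $p$-compact
groups correspond bijectively to root data $\mathbf D$ over $\Z_p$, and the
group in question is $\Out(\mathbf D)$.
\end{proof}

\section{The multiplicative part}\label{sec:mult}

Let $Q$ be any $\E_\infty$-ring. Consider the $\E_1$-algebras over $Q$ which
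are finitely generated projective as modules and whose $\pi_0$ is a commutative
\'etale $\pi_0Q$-algebra. By \cite[Theorem B]{Ram}, the functor $\pi_0$
identifies their $\infty$-category with the ordinary category of finite \'etale
$\pi_0Q$-algebras.

We say that a Hopf algebra $N$ over $Q$ has \emph{multiplicative type} if its
underlying algebra is of this kind. Monoids in coalgebras are the same as
coalgebras in $\E_1$-algebras, since both constructions are categories of
symmetric monoidal functors and the two variables can be exchanged. Therefore
\begin{equation}\label{eq:cartier}
 N\longmapsto\Spec\pi_0N
\end{equation}
is an anti-equivalence from Hopf algebras of multiplicative type to finite
\'etale commutative group schemes over $\pi_0Q$. For $Q=\Sph_p$, those of
$p$-power rank are exactly the twists $(\Sph_p^A)_\beta$, where $A$ is a finite
abelian $p$-group and $\beta\in\Aut(A)$. The pair $(A,\beta)$ is unique up to
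isomorphism.

The following is an analogue of the splitting of the connected--\'etale
sequence over a perfect field.

\begin{prop}\label{prop:split}
Every finite Hopf algebra over $\Sph_p$ has a natural decomposition
$H\simeq N\rtimes P$, where $P$ is finite and perfect, and $N$ has
multiplicative type and $p$-power rank.
\end{prop}

\begin{proof}
For an endomorphism $f$ of a finite $\Sph_p$-module $Y$, the composite
$\lim_fY\to Y\to\colim_fY$ is an equivalence. Indeed, the homotopy groups of
$Y/p$ are finite, so Fitting's lemma applies to them. Use this for
$\varphi^{\otimes I}$ on $C^{\otimes I}$, where $C$ is a finite coalgebra.
Sequential colimits commute with tensor powers, so Lemma~\ref{lem:limits} shows
that $C^\flat=\lim_\varphi C$ is computed on underlying modules and maps by an
equivalence to $\colim_\varphi C$. Thus $C^\flat$ is a natural retract of $C$.
It is perfect, its homology is $\bigcap_n\operatorname{im}\varphi_*^n$, and
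$C\mapsto C^\flat$ preserves finite products.

Put $P=H^\flat$, a retract of $H$ as a group object. In presheaves, the kernel
$N$ of $H\to P$ satisfies $H\simeq N\rtimes P$. In particular it is a retract
of $H$, so it is represented by a finite Hopf algebra. From
$P=H^\flat\simeq N^\flat\times P$ we see that $N^\flat$ has one-dimensional
homology. So for large $n$ the endomorphism $\varphi_*^n$ of
$\Lambda=\HH_*(N)$ factors through the counit.

Now apply Theorem~\ref{thm:flat} to $N$ and iterate. Through $\varphi_*^n$, the
module $\Lambda$ is projective and generated in degree zero. But this module
structure is trivial. Hence $\Lambda$ is concentrated in degree zero and its
trivial module is projective, so $\Lambda$ is semisimple. In other words, the
finite group scheme $\Spec\HH^0(N)$ is linearly reductive. It is infinitesimal
by Lemma~\ref{lem:F}. By Nagata's theorem \cite[IV, \S3, 3.6]{DG}, a connected
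linearly reductive group scheme in characteristic $p$ has multiplicative type.
So $\Lambda$ is commutative and \'etale, of $p$-power dimension.

Finally, $N$ is a finite free $\Sph_p$-module, since its homology lies in degree
zero. A separable algebra has a unique flat lift to $\Z_p$, so $\pi_0N$ is the
commutative \'etale lift of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
By Propositions~\ref{prop:split} and~\ref{prop:perfect} we have
$H\simeq N\rtimes P$ with $N=(\Sph_p^A)_\beta$ and $P=\Sph_p[G]_\gamma$. We must
determine the possible actions. Work in presheaves on finite coalgebras. There,
split extensions of $P$ by $N$ are classified by homomorphisms from $P$ to the
presheaf $\underline{\Aut}(N)$ of group automorphisms.

Let $D$ be a finite coalgebra with dual $\E_\infty$-ring $Q$. Then
$\underline{\Aut}(N)(D)$ consists of the automorphisms of the group $N\times D$
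over $D$. Dualizing over $\Sph_p$ and then over $Q$ identifies these with the
automorphisms of the Hopf algebra $Q\otimes N$ over $Q$. By \eqref{eq:cartier},
they are the $\pi_0Q$-points of the automorphism scheme of $\Spec\pi_0N$. This
scheme is finite \'etale over $\Z_p$, with geometric points $\Aut(A)$. Maps out
of an \'etale $\E_\infty$-algebra are determined on $\pi_0$
\cite[\S7.5]{HA}. So $\underline{\Aut}(N)$ is represented by the twist of
$\Sph_p[\Aut(A)]$ by conjugation with $\beta$.

By Proposition~\ref{prop:perfect}, the split extensions therefore correspond to
the actions of $\pi_0G$ on $A$ which are compatible with
$\alpha=(\gamma,\beta)$. The action can be read off from conjugation on
$\HH_0(N;\kbar)=\kbar^A$. For the action given by $H$, the twist
$(\Sph_p^A\rtimes\Sph_p[G])_\alpha$ is a split extension of $P$ by $N$ with the
same action. It is thus equivalent to $H$.

For uniqueness, start with any such twist. The Frobenius is invertible on
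$\Sph_p[G]_\gamma$. It is nilpotent on the reduced homology of
$(\Sph_p^A)_\beta$, because $\kbar[A]$ is local. Hence the given decomposition
is the natural one of Proposition~\ref{prop:split}, and this recovers
$(G,A,\alpha)$.
\end{proof}

\part{A model for all homotopy types}\label{part:all}

We now prove Theorem~\ref{thm:all}. Part~I used only the natural endomorphism
$\varphi$; here the coherent action of \cite{Nik} is essential. In
Section~\ref{sec:EMobjects} we show that Eilenberg--MacLane anima represent
cohomology on Frobenius-fixed coalgebras. In Section~\ref{sec:recognition} we
use this to build a Whitehead tower and then apply
Proposition~\ref{prop:deloop}.

\section{Eilenberg--MacLane objects}\label{sec:EMobjects}

\begin{prop}\label{prop:rep}
Let $A$ be an abelian group, $n\geq2$ and $C\in\coAlg^{\varphi=1}$. The
fundamental class induces an equivalence
\[
 \Map_{\coAlg^{\varphi=1}}\bigl(C,\Sph[K(A,n)]\bigr)\simeq\Map_{\Sp}(C,A[n]).
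\]
\end{prop}

We first work at one prime.

\begin{lemma}\label{lem:padic}
For $A$ and $n$ as above and $C\in\coAlg_p^{\varphi=1}$, the fundamental class
induces an equivalence
$\Map_{\coAlg_p^{\varphi=1}}(C,\Sph_p[K(A,n)])\simeq
\Map_{\Sp}(C,A[n]^\wedge_p)$.
\end{lemma}

\begin{proof}
Suppose first that $A=V$ is a $k$-vector space, and put $D=\Sph_p[K(V,n)]$.
The Frobenius gives a functor $C\mapsto(C,\varphi)$ from $\coAlg_p$ to
$\Fun(B\mathbb N,\Sp)$. On perfect coalgebras it is the $S^1$-equivariant
functor
\begin{equation}\label{eq:coinduced}
 \coAlg_p^{\mathrm{perf}}\longrightarrow\Fun(S^1,\Sp)
\end{equation}
adjoint to the forgetful functor, where the target has the coinduced action.
The fixed points of the target are $\Sp$, mapping to the constant diagrams. So
the Frobenius-fixed structure of $D$ makes $\iota$ a map
$(D,\varphi)\to(V[n],\id)$. For all $C\in\coAlg_p$ we obtain a natural map
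\[
 \theta_C\colon\Map_{\coAlg_p}(C,D)\longrightarrow
 \Map\bigl((C,\varphi),(V[n],\id)\bigr)=\fib(1-\varphi^*)
\]
over $\Map_{\Sp}(C,V[n])$.

We claim that $\theta$ is an equivalence. By Theorem~\ref{thm:quoted}(a), (c)
and Lemma~\ref{lem:F}, its target is also represented by $D$, compatibly with
the maps to $\Map_{\Sp}(C,V[n])$. So $\theta$ is induced by a coalgebra
endomorphism $g$ of $D$ with $\iota g\simeq\iota$. On cohomology, $g^*$
preserves products and Steenrod operations and fixes $\lambda\circ\iota$ for
every linear form $\lambda$ on $V$. By the Cartan--Serre computation, these
classes generate the cohomology of $K(V',n)$ under those operations, for each
finite-dimensional $V'\subseteq V$. The subalgebra they generate therefore
detects every homology class of $K(V,n)$. So $g_*=\id$, which proves the claim.

If $C$ is Frobenius-fixed, then $\theta_C$ is $S^1$-equivariant by
\eqref{eq:coinduced}. Taking fixed points proves the lemma for $V$.

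By Lemma~\ref{lem:EM}, the statement passes from the total space and base of a
fiber sequence of such Eilenberg--MacLane anima to its fiber. Let $A$ be free
abelian. The sequences
\[
 K(A/p^{j+1},n)\to K(A/p^j,n)\to K(A/p,n+1)
\]
prove the lemma for all $A/p^j$. To deduce it for $A$, we show that
$\Sph_p[K(A,n)]$ is the limit of the tower $\Sph_p[K(A/p^j,n)]$ in
$\coAlg_p^{\varphi=1}$. Tensor powers only replace $A$ by $A^I$, so by
Lemma~\ref{lem:limits} it suffices to show this for underlying spectra.

The fibers of $K(A,n)\to K(A/p^j,n)$ form a tower of copies of $K(A,n)$ with
transition maps $[p]$. In the convolution algebra of $\HH_*(K(A,n))$ write
$\id=1+\nu$. Then $[p^j]_*=1+\nu^{p^j}$, and $\nu^{p^j}$ vanishes below degree
$p^j$. So each reduced homology group of the fibers is pro-zero. By the Serre
spectral sequence, the cofibers $Q_j$ of
$\Sph_p[K(A,n)]\to\Sph_p[K(A/p^j,n)]$ have pro-zero mod $p$ homology groups.
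They are connective, so the Atiyah--Hirzebruch spectral sequence shows that the
homotopy groups of $Q_j/p$ are pro-zero. Hence $\lim Q_j=0$, as required.

For general $A$, choose a free resolution $A_1\to A_0$ and use the fiber
sequence $K(A,n)\to K(A_1,n+1)\to K(A_0,n+1)$.
\end{proof}

The primes are assembled by the next lemma, which does not involve the
Frobenius.

\begin{lemma}\label{lem:fracture}
Let $E$ be a $1$-connective spectrum, $D=\Sph[\Omega^\infty E]$ and
$C\in\coAlg$. The counit $D\to E$ induces a pullback square
\[
\begin{tikzcd}
 \Map_{\coAlg}(C,D)\ar[r]\ar[d]&
 \prod_p\Map_{\coAlg_p}(C^\wedge_p,D^\wedge_p)\ar[d]\\
 \Map_{\Sp}(C,E)\ar[r]&\prod_p\Map_{\Sp}(C,E^\wedge_p).
\end{tikzcd}
\]
\end{lemma}

\begin{proof}
The arithmetic square is a pullback of lax symmetric monoidal endofunctors of
$\Sp$. Composing it with $D\colon\Fin^{\op}\to\Sp$ gives a pullback square in
$\Ll$. Apply $\Map_\Ll(C,-)$ and map the result to $\Map_{\Sp}(C,-)$ of the
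arithmetic square of $E$. One face of this cube is the square in the
statement. It therefore suffices to prove that
\begin{equation}\label{eq:rational}
 \Map_\Ll(C,L\circ D)\longrightarrow\Map_{\Sp}(C,LE)
\end{equation}
is an equivalence for $L=(-)_\Q$ and $L=(\prod_p(-)^\wedge_p)_\Q$. Both
functors are exact, preserve connectivity, and have rational values.

Objects of $\Ll$ are commutative algebras for Day convolution. On $\Fin^{\op}$
this is given by
\[
 (Y\circledast Y')(I)=\bigoplus_{I=I_1\sqcup I_2}Y(I_1)\otimes Y'(I_2),
\]
which is also the formula for symmetric sequences. So the restriction $\rho$ to
symmetric sequences is symmetric monoidal. Its right adjoint
\[
 (\rho_*Y)(I)=\prod_{m\geq0}\Bigl(\prod_{I^m}Y(m)\Bigr)^{h\Sigma_m}
\]
is thus also right adjoint to $\rho$ on commutative algebras. Moreover $\rho C$
is the free commutative algebra on $C$ placed in arity one. Hence
$\Map_\Ll(C,\rho_*Y)\simeq\Map_{\Sp}(C,Y(1))$ for every commutative algebra $Y$.

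Take $Y(m)=L(E^{\otimes m})$. The counit gives a map $L\circ D\to\rho_*Y$
inducing \eqref{eq:rational}, and we show that it is an equivalence. Its value
at $I$ is obtained by substituting $E^I$ for $E$ in
\begin{equation}\label{eq:snaith}
 L\,\Sph[\Omega^\infty E]\longrightarrow
 \prod_{m\geq0}L(E^{\otimes m})^{h\Sigma_m}.
\end{equation}
Here the $m$-th component comes from the equivariant map
$\gamma_m\colon D\to D^{\otimes m}\to E^{\otimes m}$.

The Goodwillie tower $(P_m)$ of $\Sigma^\infty_+\Omega^\infty$ has layers
$(E^{\otimes m})_{h\Sigma_m}$ and converges for $1$-connective $E$ \cite{AK}.
So the fiber of $D\to P_m(E)$ is $(m+1)$-connective. The map $\gamma_m$ factors
through $P_m$, since its target is $m$-excisive. On $m$-th cross effects it is
given by the tensor product of the counits, so its restriction to the $m$-th
layer is the norm map. Now $L$ commutes with $\Sigma_m$-orbits of connective
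spectra, because $B\Sigma_m$ has finite skeleta, and the norm is an equivalence
for rational spectra. By induction
$LP_j(E)\simeq\prod_{m\leq j}L(E^{\otimes m})^{h\Sigma_m}$. Passing to the limit
shows that \eqref{eq:snaith} is an equivalence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
Take $E=A[n]$ in Lemma~\ref{lem:fracture}. By definition,
$\Map_{\coAlg^{\varphi=1}}(C,D)$ is the base change of the top row along the map
from $\prod_p\Map_{\coAlg_p^{\varphi=1}}(C^\wedge_p,D^\wedge_p)$. By
Lemma~\ref{lem:padic}, this product maps by an equivalence to the lower right
corner. Pasting the two pullback squares gives the result.
\end{proof}

\section{The recognition of group rings}\label{sec:recognition}

In this section $\Cc=\coAlg^{\varphi=1}$. We verify the hypotheses of
Proposition~\ref{prop:deloop}.

\begin{prop}\label{prop:sc}
If $C$ is a simply connected pointed object of $\Cc$, then $\Pt(C)$ is simply
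connected and the counit $\Sph[\Pt C]\to C$ is an equivalence.
\end{prop}

\begin{proof}
We construct a tower of pointed objects $C_n$ with $C_2=C$ and $\bar C_n$
$n$-connective. Given $C_n$, put $A_n=\pi_n\bar C_n$ and
$B_n=\Sph[K(A_n,n)]$. By Proposition~\ref{prop:rep}, the truncation
$\bar C_n\to A_n[n]$ defines a pointed map $C_n\to B_n$. Let $C_{n+1}$ be its
fiber. The map $C_n\to B_n$ is an isomorphism on integral homology through degree
$n$, and $\HH_{n+1}(K(A_n,n);\Z)=0$. So its cofiber is $(n+2)$-connective. By
Lemma~\ref{lem:fiber}, the same holds for $C_{n+1}\to\Sph$. Thus
$\bar C_{n+1}$ is $(n+1)$-connective.

Put $X_n=\Pt(C_n)$. Proposition~\ref{prop:rep} shows that the unit
$K(A_n,n)\to\Pt(B_n)$ is an equivalence. We get fiber sequences
\[
 X_{n+1}\longrightarrow X_n\longrightarrow K(A_n,n).
\]
By Lemma~\ref{lem:limits} we have $\lim C_n=\Sph$, so $\lim X_n$ is
contractible. The fibers of $X_{j+1}\to X_j$ are copies of $K(A_j,j-1)$. Hence
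the fibers of $*\simeq\lim X_j\to X_n$ are $(n-2)$-connected, and $X_n$ is
$(n-1)$-connected.

The counit $\epsilon_n\colon\Sph[X_n]\to C_n$ therefore has $n$-connective
cofiber. It is a map over $B_n$, and by Lemma~\ref{lem:EM} the induced map on
fibers is $\epsilon_{n+1}$. By Lemma~\ref{lem:fiber}, the cofibers of all the
$\epsilon_n$ have the same connectivity. So they all vanish.
\end{proof}

\begin{lemma}\label{lem:pi0}
If $C\in\Cc$ and $\pi_0C$ is free abelian, then $\pi_0C$ has a basis of
grouplike elements.
\end{lemma}

\begin{proof}
Put $P=\pi_0C$. The ordinary coalgebra $P_\Q$ is the union of its
finite-dimensional subcoalgebras $W$. Each $W$ lies in the span of finitely many
elements of a basis of $P$. So $P_W=P\cap W$ is a finitely generated direct
summand of $P$. It is a subcoalgebra, because
$(P\otimes P)\cap(W\otimes W)=P_W\otimes P_W$.

The dual ring $\mathcal O$ of $P_W$ is finite free over $\Z$. For every prime
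$p$, the ring $\mathcal O/p$ is a quotient of $\HH^0(C;\Fp)$, in which $x^p=x$
by Lemma~\ref{lem:F}. So $\mathcal O$ is \'etale over $\Z$. By Minkowski's
theorem it is a product of copies of $\Z$. Thus each $P_W$, and hence $P$, is
spanned by grouplike elements. These are linearly independent, as they are so
in $P_\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Pointed connected anima are equivalent to group anima via $\Omega$. We
consider the adjunction between $\Sph[-]$ and $\Pt$ on group objects.

Let $H$ be a Frobenius-fixed Hopf algebra with $\pi_0H$ free abelian. By
Lemma~\ref{lem:pi0} and Proposition~\ref{prop:sc}, applied to $BH^\circ$, the
hypotheses of Proposition~\ref{prop:deloop} hold. So the counit
$\Sph[\Pt H]\to H$ is an equivalence.

For a group anima $G$, the group $\pi_0\Sph[G]=\Z[\pi_0G]$ is free abelian. By
the previous paragraph and the triangle identity, the unit $G\to\Pt\Sph[G]$
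becomes an equivalence after applying $\Sph[-]$. It is thus a bijection on
components and an integral homology isomorphism on each of them. Components of
groups are simple anima, so the unit is an equivalence.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:all}, ``free'' cannot be weakened to ``torsion-free''. The
functor $Y\mapsto Y\times_\Q\Sph$, from rational spectra with a map to $\Q$ to
spectra, is symmetric monoidal, as one checks rationally and mod $p$. Apply it
to the Hopf algebra $\Q[x]$ with $x$ primitive of degree zero. The result is a
Hopf algebra $\Sph\oplus x\Q[x]$ all of whose $p$-completions are terminal. It
is therefore Frobenius-fixed, but it is not a group ring.
\end{remark}

\end{document}
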